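\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
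\newcommand{\tp}{\mathrm{top}}

\begin{document}
\title[Holomorphic symplectic manifolds with $b_2=5$]
{Stable bundles on Kodaira surfaces and holomorphic symplectic manifolds with $b_2=5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct compact simply connected irreducible holomorphic symplectic manifolds, of dimensions four and six, whose second Betti number is five. They are not homotopy equivalent to compact K\"ahler manifolds, to Bogomolov--Guan manifolds, or to Shafarevich--Tate twists of the known hyperk\"ahler manifolds. The fourfold comes from a non-compact moduli space of stable bundles on a Kodaira surface, which is shown to have a smooth holomorphic symplectic compactification.
\end{abstract}

\maketitle

\section{Introduction}

Moduli spaces of sheaves on K3 and abelian surfaces account for all the known deformation types of compact hyperk\"ahler manifolds. In the absence of strictly semistable sheaves, they give two infinite series. In two exceptional cases, O'Grady \cite{OG1,OG2} found a smooth symplectic compactification of a non-compact moduli space, which led to his sporadic examples. There is a third class of compact symplectic surfaces, the primary Kodaira surfaces, and these are not K\"ahler. Br\^{\i}nz\u{a}nescu and Moraru \cite{BM3} described their moduli spaces of stable rank-2 bundles as holomorphic symplectic integrable systems, and Toma \cite{To} gave conditions for compactness. The search for new symplectic manifolds is a main motivation for the subject (see \cite{AMT,Bou}). So far, simply connected examples have come only from rank one: they are the manifolds of Guan and Bogomolov \cite{Gu,Bo}, obtained from Douady spaces of points. These are the only series of non-K\"ahler deformation types described in the literature, and they have $b_2=6$ (see \cite{KR}). In this paper, we construct non-K\"ahler counterparts of the sporadic examples.

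A compact complex manifold is called {\em irreducible holomorphic symplectic} if it is simply connected and its space of holomorphic 2-forms is spanned by a closed non-degenerate form. Our main result (Theorem \ref{main}) is that there exist such manifolds $Y$, of dimensions $4$ and $6$, with
\[ b_2(Y)=5. \]
To our knowledge, this is smaller than the second Betti number of any previous example. The known K\"ahler ones have $b_2\geq 7$, and a Shafarevich--Tate twist lowers $b_2$ by at most one, by a theorem of Abasheva \cite{Ab}.

Let us explain where these manifolds come from. A bundle on a Kodaira surface $X$ is encoded by a twisted sheaf on its {\em spectral curve}, which lies in the abelian surface $J(X)$. Since the degree on $X$ is not a topological invariant, the stability condition on a reducible spectral curve varies with the curve, and it does not return to its initial value when the curve moves around a loop. Strictly semistable bundles therefore appear along real walls, and there is no reason to expect a complex compactification. We exhibit moduli spaces for which, nevertheless, the two sides of every wall are canonically isomorphic. They have a smooth symplectic compactification, independent of the metric, and the fourfold $Y$ is obtained from it in the way that Bogomolov obtains Guan's manifolds from Douady spaces (Theorem \ref{compactification}). The monodromy of the stability condition leaves a trace: it exchanges the two components of the reducible fibres of a Lagrangian fibration on $Y$. Compared with a generalised Kummer manifold, $Y$ thus loses two classes, namely the relative polarisation and the difference of the two components.

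We use several known ideas. The manifold $Y$ is obtained by regluing the Lagrangian fibration of Debarre \cite{De}, whose total space was studied by Yoshioka \cite{Yo}. Twists of such fibrations by gerbes appear in \cite{DP,Mar,HM}. Our treatment of the symplectic form and our use of the Leray spectral sequence follow Abasheva and Rogov \cite{AR,Ab}, who reglue by flows of vertical vector fields. We need translations that are not of this form; the corresponding disconnected group schemes were studied by Kim \cite{Ki}. That a divisorial wall need not change a moduli space is familiar from the projective case (see, for example, \cite{BaMa}). The new point is that a gerbe with non-torsion topological class produces monodromy across such walls.

The second section concerns sheaves on curves in an abelian surface; we prove there that translations by line bundles of arbitrary multidegree and total degree zero are regular. In the third section, we construct $Y$ and compute its invariants. Bundles on Kodaira surfaces are treated in the last section, which is not needed for Theorem \ref{main}.

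\section{Sheaves on spectral curves}

Let $A$ be an abelian surface and set $\hat A=\Pic^0(A)$. Let $E\subset A$ be an elliptic curve, and let $q:A\to\bar E:=A/E$ be the quotient map, with fibres $E_t$. Fix an ample line bundle $L$ with
\[ L\cdot E=2,\qquad L^2=2n,\qquad n\in\{3,4\}, \]
and set $m=n-1$. We use the same letter for a divisor, its line bundle and its cohomology class. We make the following assumption:
\begin{equation}\label{generic}
\parbox{0.8\textwidth}{\em if $L$ is numerically equivalent to a sum of two non-zero effective divisors, then one of them is a sum of fibres of $q$.}
\end{equation}

\begin{example}\label{example}
Let $B$ be an elliptic curve without complex multiplication, let $r>n$, and let $\varphi:B\to T^*$ be an isogeny with cyclic kernel of order $2r-n$; thus $\Hom(B,T^*)=\Z\varphi$. Take $A=B\times T^*$ and $E=B\times\{0\}$. Divisor classes $D$ on $A$ correspond to triples $(x,\psi,y)$, where $x=D\cdot(\{b\}\times T^*)$, $y=D\cdot E$, and $\psi\in\Hom(B,T^*)$ is the linear part of the map that sends $b$ to the sum of the points of $D$ over $b$. We have $D^2=2(xy-\deg\psi)$.

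Let $L=(r,\varphi,2)$. If \eqref{generic} failed, $L$ would be the sum of two effective classes $(x_i,k_i\varphi,1)$ with $k_1+k_2=1$. Effective classes have non-negative square, so we would get $r=x_1+x_2\geq\deg\varphi=2r-n$, which is false.
\end{example}

\subsection{The linear system}

Let $\cH$ be the variety of all curves algebraically equivalent to $L$, and let $P=|L|\cong\mathbb{P}^m$. We denote by $\xi$ the hyperplane class of $P$ and its pullbacks, by $\cC\subset A\times P$ the universal curve, and by $p:\cC\to P$ the projection. The singular, the non-integral and the non-reduced curves form subsets $\Delta\supset R\supset S$ of $P$. For a space over $P$ or $\cH$, a subscript indicates the part lying over a given subset.

\begin{lemma}\label{curves}
(i) Every curve in $\cH$ has the form $C_0+E_{t_1}+\dots+E_{t_k}$, where $C_0$ is integral, $C_0\cdot E=2$, and $k\leq n-2$. The set $S$ is finite, and it is empty if $n=3$.

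(ii) The system $|L|$ has no base points, so $\cC$ is a projective bundle over $A$.

(iii) The variety $\tilde R=\{(t,C)\in\bar E\times P: E_t\subset C\}$ is a projective bundle over $\bar E$, and it maps birationally onto $R$, which is a hypersurface. A general curve in $R$ consists of two smooth components meeting transversally in two points.

(iv) The divisor $\cD=A\times_{\bar E}\tilde R\subset\cC$ is a hyperplane subbundle of $\cC\to A$, of class $\xi+nE-L$.
\end{lemma}

\begin{proof}
The form of the curves follows from \eqref{generic}, and the bound on $k$ from $0\leq C_0^2=2n-4k$. A non-reduced curve must be $C_0+2E_t$, with $n=4$ and $C_0$ elliptic. All such curves are translates of one another, so only finitely many lie in $P$. This proves (i).

By \eqref{generic}, $L$ is primitive, hence of type $(1,n)$. The class $L-E$ is ample of type $(1,n-2)$. If a polarisation of type $(1,d)$, $d\geq2$, has a fixed component, then it is numerically $F'+dF$ for elliptic curves with $F\cdot F'=1$. Otherwise its general member is smooth, and it has no base points when $d\geq3$ \cite[\S10.1]{BL}. For $L$, and for $L-E$ when $n=4$, the first alternative and \eqref{generic} would make $F$ a fibre of $q$. This is impossible because both classes have degree $2$ on $E$. We obtain (ii), and also that $|L-E|$ has a smooth member if $n=4$. If $n=3$, its only member is an integral theta divisor by (i), and so is again smooth.

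The fibre of $\tilde R$ over $t$ is $|L-E_t|\cong\mathbb{P}^{n-3}$. A smooth member of $|L-E|$ is transverse to a general $E_t$, and some translate of their union lies in $P$. This gives (iii).

Since $H^1(A,L-E_t)=0$, the map $H^0(A,L)\to H^0(E_t,L)$ is onto for all $t$. Therefore $\cD$ is a hyperplane subbundle, cut out by the natural map on $\cC$ from $\cO_P(-1)$ to the line bundle $\ker(q^*q_*L\to L)$. The latter has class $nE-L$, because $q_*L$ has rank $2$ and degree $n$.
\end{proof}

\subsection{Simple sheaves}

Let $M$ be the moduli space of $L$-semistable pure one-dimensional sheaves $F$ on $A$ with $\chi(F)=1$ and Fitting support in $\cH$. Their slope is $1/2n$, whereas a sheaf supported on a sum of $k\leq n-2$ fibres of $q$ has slope in $\frac{1}{2k}\Z$. By \eqref{generic}, the polarisation $L$ therefore lies on no wall, and $M$ is a smooth irreducible projective variety of dimension $2n+2$ \cite{Mu,Yo}. Since $\chi(F)=1$, there is a universal sheaf $\cF$ on $A\times M$.

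Let $\Spl$ be the moduli space of simple pure sheaves $F$ with $\chi(F)=1$ whose Fitting support is a {\em reduced} curve in $\cH$; thus $F$ is torsion-free of rank one on this curve. It is a non-Hausdorff complex manifold of dimension $2n+2$, with tangent space $\Ext^1(F,F)$, and it carries local universal families \cite{AK,Mu}.

Fix a reduced curve in $\cH$, containing $k$ fibres of $q$, and choose disjoint discs in $\bar E$ around their images. Let $V\subset\cH$ be a small neighbourhood of this curve. Every curve in $V$ is reduced, contains at most one fibre over each disc, and contains no other fibre. We write $E_i$ for its component over the $i$-th disc, if there is one. For a torsion-free sheaf $F$ of rank one on such a curve, let $F^i$ be its largest subsheaf supported on $E_i$, and let $F_i$ be $F|_{E_i}$ modulo torsion. Then $F^i\subset F_i$ are line bundles on $E_i$. An endomorphism of $F$ is a scalar on each component, so $F$ is simple if and only if it is indecomposable, that is, $F^i\neq F_i$ for all $i$. Hence $\Spl_V$ is the union of the sets
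\[ M_V(w)=\{F:\ \chi(F^i)<w_i\leq\chi(F_i)\ \text{whenever $E_i$ is present}\},
\qquad w\in\Z^k. \]
As in the case of stability, these sets are open by the properness of relative Quot spaces. Since the $E_i$ are disjoint, $L$-stability amounts to $\chi(F^i)<1/n<\chi(F_i)$ for all $i$. Thus $M_V(1,\dots,1)=M_V$.

\begin{proposition}\label{retraction}
There is a holomorphic map $\rho:\Spl\to M$ over $\cH$ that is the identity on sheaves with integral support and restricts to an isomorphism $M_V(w)\to M_V$ for all $V$ and $w$ as above. Locally on $\Spl$, the sheaf $\rho^*\cF$ is isomorphic to the universal family on the complement of the components $E_i$ of the supports.
\end{proposition}

\begin{proof}
We compare $U=M_V(w)$ with $U'=M_V(w')$, where $w'$ is obtained by adding $1$ to one entry of $w$, say the first. The points of $U\setminus U'$ and of $U'\setminus U$ are, respectively, the non-split extensions
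\[ 0\to H\to F\to G\to 0\qquad\text{and}\qquad 0\to G\to F'\to H\to 0. \]
The same pairs $(G,H)$ occur in both cases: $G$ is a line bundle on $E_1$ with $\chi(G)=w_1$, and $H$ is a torsion-free sheaf of rank one on the residual curve, with $\chi(H)=1-w_1$, that satisfies the inequalities at $E_2$ if this component is present. In particular, $H$ is simple. There are no non-zero maps between $G$ and $H$, so $\Ext^1(G,H)$ and $\Ext^1(H,G)$ are Serre dual spaces of dimension $E\cdot(L-E)=2$.

Let $e\in\Ext^1(G,H)$ be the class of $F$. We claim that the composition
\[ o:\Ext^1(F,F)\to\Ext^1(F,G)\to\Ext^1(H,G) \]
has image the line $e^\perp$. The image of the second map is the kernel of the product with $e$, which takes values in $\Ext^2(G,G)=\C$; this kernel is $e^\perp$. The first map is onto, because $\Ext^2(F,H)\to\Ext^2(F,F)$ is dual to the surjection $\Hom(F,F)\to\Hom(H,F)=\Hom(H,H)=\C$, and so is injective. This proves the claim.

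Let $\mathcal{U}$ be a local universal family on $A\times U$. Let $Q$ be the relative Quot space of its quotients of class $E$ and Euler characteristic $w_1$ that lie over the first disc. Since $\chi(F_1)\geq w_1$ on $U$, such a quotient of $F$ must equal $F_1$. Thus $Q\to U$ is proper and injective, with image $U\setminus U'$. The exact sequence \cite[Proposition 2.2.7]{HL}
\[ 0=\Hom(H,G)\to T_FQ\to\Ext^1(F,F)\stackrel{o}{\to}\Ext^1(H,G) \]
shows that it is a closed embedding and that $\dim T_FQ=2n+1$. On the other hand, $G$, $H$ and $[e]$ vary with $2$, $2n-2$ and $1$ parameters, respectively. Hence $Q$ is a smooth hypersurface in $U$.

Let $\mathcal{U}'$ be the kernel of the map from $\mathcal{U}$ onto the universal quotient on $A\times Q$. It is flat over $U$, because the quotient is flat over the Cartier divisor $Q$. Restrict these families to a disc, with coordinate $s$, that is transverse to $Q$ at $F$. The fibre $\mathcal{U}'/s\mathcal{U}'$ is an extension of $\mathcal{U}'/s\mathcal{U}=H$ by $s\mathcal{U}/s\mathcal{U}'=G$. It is obtained from the self-extension $\mathcal{U}/s^2\mathcal{U}$ of $F$ by pulling back to $H$ and pushing out to $G$. Its class is therefore the image under $o$ of a normal vector to $Q$, and so it spans $e^\perp$.

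Consequently, $\mathcal{U}'$ defines a holomorphic map $U\to U'$ over $V$. It is the identity on $U\cap U'$, and it is given on the complement by $(G,H,[e])\mapsto(G,H,e^\perp)$. It is bijective, hence an isomorphism.

Composing such maps and their inverses, we obtain isomorphisms $M_V(w)\to M_V$ that are the identity on sheaves with integral support. These sheaves are dense and $M$ is Hausdorff, so the isomorphisms glue to a map $\rho$. The last assertion holds because $\mathcal{U}'$ differs from $\mathcal{U}$ only along $E_1$.
\end{proof}

\subsection{The Prym fibration}

The determinant of the Fourier--Mukai transform on $A$ defines a map $\Nm:M\to A$, which is the second component of the Albanese map of $M$ \cite{Yo}. Applied to $[N]-[\cO_C]$, it also attaches a holomorphic map $\Nm(N):V\to A$ to every line bundle $N$ on $\cC_V$, for $V\subset P$ open. With a suitable choice of sign, $\Nm(\cO_C(\sum k_ix_i))=\sum k_ix_i$ on a smooth curve $C$, and $\Nm(F\otimes N)=\Nm(F)+\Nm(N)$ when $\deg N=0$. On the restrictions of elements of $\hat A$, the norm induces an isogeny $\hat A\to A$ that does not depend on $C$; its kernel is a group $\Gamma\cong(\Z/n)^2$.

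Set $K=M_P\cap\Nm^{-1}(0)$, and let $f:K\to P$ be the support map. Tensor product makes $\hat A\times K\to M_P$ an \'etale $\Gamma$-covering. We use the following facts.

\begin{itemize}
\item[(a)] The manifold $K$ is deformation equivalent to a generalised Kummer variety of dimension $2m$. It is thus simply connected, has a symplectic form $\sigma$, and satisfies $b_2(K)=7$. If $L^\perp\subset H^2(A,\Q)$ is the orthogonal complement of $L$, then
\[ \theta:L^\perp\oplus H^4(A,\Q)\to H^2(K,\Q),\qquad
x\mapsto[\pr_{K*}(\ch(\cF)\cup x)]_2, \]
is injective \cite[Theorem 0.2]{Yo}.
\item[(b)] The map $f$ is an equidimensional Lagrangian fibration with connected fibres \cite{De,Mat}. It is smooth over $P\setminus\Delta$, where its fibres are torsors under the abelian varieties $\ker(\Nm:\Pic^0(C)\to A)$.
\item[(c)] If $C$ is reduced, then line bundles are dense in $M_C$ \cite{MRV}, and hence in $K_C$. The map $f$ is smooth at these line bundles, since the relative Picard space of a family of curves is smooth.
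\end{itemize}
In particular, $f$ has local sections near every point of $P\setminus S$.

\begin{lemma}\label{fibres}
There is a Zariski open set $P^\circ\subset P\setminus S$, whose complement has codimension at least two, such that $K_C$ is irreducible for $C\in P^\circ\setminus R$ and has exactly two components for $C=C_0+E_t\in R^\circ:=R\cap P^\circ$. These components are the closures of the sets of line bundles with $\chi(F|_{E_t})=1$ and $\chi(F|_{E_t})=2$.
\end{lemma}

\begin{proof}
The line bundles in $K_C$ of a given multidegree form a torsor under the kernel of $\Nm:\Pic^0(C)\to A$, where $\Pic^0(C)$ is the identity component of $\Pic(C)$. This kernel is connected if the normalisation $\tilde C$ induces a surjection $H_1(\tilde C,\Z)\to H_1(A,\Z)$. For a general curve in $R$, this holds by the Lefschetz theorem, because $C_0$ is smooth and ample; and stability allows just the two multidegrees listed.

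Suppose that $C$ is integral and that the map is not surjective. Then $\tilde C$ lifts to an \'etale cover of $A$ of some prime degree $l$. The preimage of $C$ is the sum of $l$ translates of a curve $C'$ that maps birationally onto $C$, so $(C')^2=2n/l$. There are countably many choices for the cover and for the linear equivalence class of $C'$, and $\dim|C'|=n/l-1\leq m-2$. Such curves therefore do not fill a dense open subset of any hypersurface of $P$.
\end{proof}

Let $V\subset P\setminus S$ be open, and let $N$ be a line bundle on $\cC_V$ of total degree zero on the fibres. We define
\[ g_N:M_V\to M_V,\qquad g_N(F)=\rho(F\otimes N). \]

\begin{lemma}\label{translations}
(i) The map $g_N$ is an automorphism over $V$, which acts by translation on the smooth fibres and commutes with $\hat A$. Moreover, $g_{N\otimes N'}=g_Ng_{N'}$.

(ii) Locally on $M_V$, the sheaves $g_N^*\cF$ and $\cF\otimes N$ are isomorphic away from $\cD$.

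(iii) If $\Nm(N)=0$, then $g_N$ preserves $K_V$. For $C=C_0+E_t\in R^\circ\cap V$, it exchanges the two components of $K_C$ if and only if $\deg N|_{E_t}$ is odd.
\end{lemma}

\begin{proof}
Over smooth curves, $g_N$ is the tensor product by $N$. Statement (i) and the first part of (iii) follow by density, and (ii) follows from Proposition \ref{retraction}. The line bundle $\cO_\cC(\cD)$ is trivial over $P\setminus R$, so $\rho(F\otimes\cO_\cC(\cD))=\rho(F)$, again by density. It has degree $-2$ on $E_t$, by Lemma \ref{curves}(iv). Hence the component of $\rho(F)$, for a line bundle $F$ on $C$, is determined by the parity of $\chi(F|_{E_t})$.
\end{proof}

\section{Twisted Prym fibrations}

\subsection{Construction}\label{construction}

For a complex manifold $Z$ and a class $\beta\in H^2(Z,\cO^*)$, we denote by $\beta^\tp$ the image of $\beta$ in $H^3(Z,\Z)$. A {\em trivialisation} of $\beta$ on an open set is a $\beta$-twisted line bundle there; two trivialisations differ by an ordinary line bundle. Fix a class $a\in H^1(A,\Z)$ such that
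\begin{equation}\label{odd}
q_*(a\cup L)\notin 2H^1(\bar E,\Z).
\end{equation}

\begin{lemma}\label{class}
Such classes exist, and they satisfy $a\cup E\neq0$.
\end{lemma}

\begin{proof}
Let $b_1,b_2$ be a basis of $q^*H^1(\bar E,\Z)$. It extends to a basis of $H^1(A,\Z)$, and $b_1\cup b_2=\pm E$. If \eqref{odd} failed for all $a$, then $L\cup b_1$ and $L\cup b_2$ would be even, so $L$ or $L-E$ would be divisible by $2$. However, both are primitive. Finally, if $a\cup E=0$, then $a=q^*b$ for an integral class $b$, and $q_*(a\cup L)=2b$.
\end{proof}

Since $H^3(A,\cO)=0$, we can choose $\alpha\in H^2(A,\cO^*)$ with $\alpha^\tp=-a\cup L$. Let $\lambda\in H^2(A\times P,\cO^*)$ be the cup product of $a$ with the class of $\cO_P(1)$, the sign being chosen so that $\lambda^\tp=a\cup\xi$. On $\cC$, we set $\beta=\alpha+\lambda$. By Lemma \ref{curves}(iv),
\begin{equation}\label{beta}
\beta^\tp=a\cup(\xi-L)=a\cup\cD-n\,a\cup E.
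\end{equation}

The fibres of $p$ are curves, so $R^2p_*\cO^*=0$. We can thus cover $P$ by balls $V_i$ such that $\alpha$ has a trivialisation $\tau_i$ on $\cC_{V_i}$. The class $\lambda$ has trivialisations $\lambda_i$ on $A\times V_i$, whose ratios are families of elements of $\hat A$. Over $V_{ij}=V_i\cap V_j$, consider the line bundles
\[ N_{ij}=(\tau_j\otimes\lambda_j)\otimes(\tau_i\otimes\lambda_i)^{-1}. \]
They form a cocycle that represents the image of $\beta$ in $H^1(P,R^1p_*\cO^*)$. Their degrees on the fibres of $p$ form a coboundary, because $H^1(P,\Z)=0$. Every curve in $P$ has a smooth point, so we may assume that $p$ has a section over each $V_i$. After tensoring the $\tau_i$ by multiples of these sections, we have $\deg N_{ij}=0$.

\begin{lemma}\label{norm}
After tensoring the $\tau_i$ by suitable families of elements of $\hat A$, we also have $\Nm(N_{ij})=0$.
\end{lemma}

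\begin{proof}
The maps $\Nm(N_{ij})$ define a class in $H^1(P,\cO(A))\cong H^2(P,H_1(A,\Z))\cong\Z^4$, where $\cO(A)$ is the sheaf of holomorphic maps to $A$. This class is determined by its restriction to a general line $\ell$. The surface $\cC_\ell$ is the blow-up of $A$ at $2n$ points, and $L-\xi$ is the sum of the exceptional curves. By \eqref{beta}, $\beta^\tp$ vanishes on $\cC_\ell$. Thus $\beta|_{\cC_\ell}$ comes from the divisible group $H^2(\cC_\ell,\cO)$, and its image in $\Z^4$ is zero. The cocycle $\Nm(N_{ij})$ is therefore the coboundary of maps $V_i\to A$, and these lift to $\hat A$.
\end{proof}

Finally, we remove each point of the finite set $S$ from all but one of the $V_i$, so that the $V_{ij}$ avoid $S$ for $i\neq j$.

\begin{definition}\label{Y}
Let $Y$ be the space obtained by gluing $K_{V_j}$ to $K_{V_i}$, over $V_{ij}$, by means of the automorphism $g_{ij}=g_{N_{ij}}$.
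\end{definition}

By Lemma \ref{translations}, $Y$ is a compact connected complex manifold of dimension $2m$. It has a map to $P$, again denoted by $f$, that is isomorphic to $K\to P$ locally on $P$.

\subsection{Holomorphic forms}

\begin{proposition}\label{forms}
The space $H^0(Y,\Omega^2_Y)$ is spanned by a closed non-degenerate form, for which $f$ is Lagrangian.
\end{proposition}

\begin{proof}
Away from $\Delta$, the translation $g_{ij}$ is locally the time-one flow of the vector field dual to the pullback of a 1-form on the base. Hence $g_{ij}^*\sigma-\sigma=f^*\omega_{ij}$ for a closed holomorphic 2-form $\omega_{ij}$ on $V_{ij}\setminus\Delta$. Pulling back by local sections of $f$, we see that $\omega_{ij}$ extends to $V_{ij}$. The sheaf of closed 2-forms on $P$ has no $H^1$, because $H^0(P,\Omega^3)=H^1(P,\Omega^2)=0$. So $\omega_{ij}=\omega_j-\omega_i$ with $\omega_i$ closed, and the forms $\sigma+f^*\omega_i$ glue to a closed form $\sigma_Y$. It is non-degenerate, since $(\sigma+f^*\omega_i)^m=\sigma^m$, and it vanishes on the fibres.

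Let $\omega$ be any holomorphic 2-form on $Y$, and let $Y_C$ be a general fibre. For $v\in T_CP$, let $c_v:H^{1,0}(Y_C)\to H^{0,1}(Y_C)$ be the derivative of the period map. The restriction of $\omega$ to $Y_C$ is an element of $\Lambda^2H^{1,0}(Y_C)$ that lifts to a section of $\Omega^2_Y|_{Y_C}$. It is therefore annihilated by the connecting map of the conormal sequence, that is, by all the maps $c_v\otimes1$. The form $\sigma_Y$ identifies $H^{1,0}(Y_C)$ with $T_CP$, in such a way that $c_v(v')=c_{v'}(v)$ \cite{DM}. The common kernel of the $c_v$ is thus the kernel of the differential of the period map.

This kernel is zero for general $C$, because the period map has countable fibres. Indeed, $\Pic^0(C)$ is isogenous to $A\times Y_C$, so by the Torelli theorem $Y_C$ determines the abstract curve $C$ up to countably many choices. A curve has countably many maps to $A$ up to translation, and only finitely many translates of a given curve lie in $P$.

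Hence $\omega$ vanishes on the smooth fibres. On the open set where $f$ is a submersion, both $\omega$ and $\sigma_Y$ then map the relative tangent bundle to $f^*\Omega^1_P$, the latter isomorphically. Their ratio is an endomorphism of $f^*\Omega^1_P$. It is constant on the smooth fibres, descends to $P\setminus S$ by means of local sections, and extends to $P$ by Hartogs' theorem. Since $\Omega^1_P$ is simple, it is a scalar $c$. Then $\omega-c\sigma_Y$ is a section of $f^*\Omega^2_P$ on the same open set. It descends to $P$ in the same way, and so it is zero.
\end{proof}

\subsection{The fundamental group}

\begin{proposition}\label{pi1}
The manifold $Y$ is simply connected. For $\Lambda=\Q$ or $\Z/k$, the sheaves $R^1f_*\Lambda$ of $K$ and of $Y$ are isomorphic, and they have no non-zero global sections.
\end{proposition}

\begin{proof}
Let $V$ be $P$ or a ball in $P$, and let $C\in V\setminus\Delta$. The map $\pi_1(Y_{V\setminus\Delta})\to\pi_1(Y_V)$ is onto. The image of $\pi_1(Y_C)$ in $\pi_1(Y_V)$ is therefore normal, and the quotient is a quotient of $\pi_1(V\setminus\Delta)$. The latter group is normally generated by small loops around $\Delta$, and local sections of $f$ lift these to contractible loops in $Y_V$. Thus $\pi_1(Y_C)\to\pi_1(Y_V)$ is onto.

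It follows that $\pi_1(Y)$ is a finitely generated abelian group, and that the stalks of $R^1f_*\Lambda$ inject into the cohomology of nearby smooth fibres. Since translations act trivially on this cohomology, the $g_{ij}$ act trivially on $R^1f_*\Lambda$. This sheaf is thus the same for $K$ and $Y$.

Let $\ell\subset P$ be a general pencil and let $x$ be one of its base points. On the smooth members of $\ell$, the line bundles $\cO_C((n+1)x)$ have Euler characteristic $1$. Their norm is constant, because $\ell$ is rational. After tensoring by a fixed element of $\hat A$, they give a rational section of $K_\ell\to\ell$, which extends to a section. Hence the last map of the exact sequence
\[ 0=H^1(K,\Lambda)\to H^0(P,R^1f_*\Lambda)\to H^2(P,\Lambda)\to H^2(K,\Lambda) \]
is injective, and $H^0(P,R^1f_*\Lambda)=0$. The Leray spectral sequence of $Y$ now gives $H^1(Y,\Z/k)=0$ for all $k$, so $\pi_1(Y)$ is trivial.
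\end{proof}

\subsection{The second cohomology group}

Cohomology is now taken with rational coefficients, unless otherwise stated. Let $Z$ be either $K$ or $Y$. Since $f$ is equidimensional, $H^2(Z)=H^2(Z_{P^\circ})$. We set
\[ W(Z)=\ker\big(H^2(Z)\to H^0(P,R^2f_*\Q)\big), \]
and we define $W^\circ(Z)\supset W(Z)$ in the same way, with $P^\circ$ in place of $P$. Let $\cT_Z\subset R^2f_*\Q|_{P^\circ}$ be the subsheaf of sections supported on $\Delta$. We shrink $P^\circ$ in codimension two whenever necessary.

\begin{lemma}\label{monodromy}
The sheaf $\cT_K$ is constant of rank one on $R^\circ$, and is generated by the class of a divisor $D_1\subset K$. The sheaf $\cT_Y$ is a non-constant local system of rank one on $R^\circ$; in particular, $H^0(P^\circ,\cT_Y)=0$.
\end{lemma}

\begin{proof}
Apply the decomposition theorem \cite{BBD} to $K\to P$. We may assume that $\Delta\cap P^\circ$ is smooth and that, on $P^\circ$, each summand of $Rf_*\Q$ is a shift of a local system on $\Delta$, or a shift of the direct image of a local system on the complement of $\Delta$. Sheaves of the second kind have no sections supported on $\Delta$. So the stalks of $\cT_K$ come from $H^2$ with supports in $f^{-1}(\Delta)$, and are spanned by the classes of the components of $f^{-1}(\Delta\cap V)$, for small balls $V$.

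By (c) and Lemma \ref{fibres}, there is one such component near a point outside $R$, and there are two near a point of $R^\circ$. They have multiplicity one in $f^*\Delta$, whose class is locally zero. Thus $\cT_K$ is supported on $R^\circ$ and is generated by $D_1=-D_2$, where $D_1$ and $D_2$ are the global divisors given by the two multidegrees in Lemma \ref{fibres}. The generator is non-zero on each fibre $K_C$ over $R^\circ$. Indeed, $K_C$ is connected and projective, so its second component contains a curve that meets $D_1$ without lying in it.

By Lemma \ref{translations}(iii), $\cT_Y$ is the local system with transition functions $(-1)^{\kappa_{ij}}$, where $\kappa_{ij}=\deg N_{ij}|_{E_t}$. The integers $\kappa_{ij}$ form a cocycle on the whole of $\tilde R$. Its class $\kappa\in H^1(\tilde R,\Z)$ is the image of $\beta|_\cD$ under
\[ H^2(\cD,\cO^*)\to H^1(\tilde R,R^1p'_*\cO^*)\to H^1(\tilde R,R^2p'_*\Z), \]
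where $p':\cD\to\tilde R$ is the projection. By the naturality of the Leray spectral sequence, $\kappa$ is, up to sign, the integral of $\beta^\tp$ along the fibres of $p'$. Since $\xi$ is pulled back from $\tilde R$, the term $a\cup\xi$ in \eqref{beta} contributes nothing, and $\pm\kappa$ is the pullback of $q_*(a\cup L)$. The maps $\pi_1(R^\circ)\to\pi_1(\tilde R)\to\pi_1(\bar E)$ are onto, so $\kappa$ is non-zero modulo $2$ on $R^\circ$ by \eqref{odd}.
\end{proof}

\begin{lemma}\label{kummer}
We have $\dim W(K)=\dim W^\circ(K)=5$. The image of $H^2(K)$ in the cohomology of a smooth fibre is spanned by an ample class.
\end{lemma}

\begin{proof}
Let $x\in\langle L,E\rangle^\perp\oplus H^4(A)$. By Lemma \ref{curves}(i), $x$ restricts to zero on every curve $C\in P$. On $A\times K_C$, the class $\ch(\cF)$ lifts to cohomology with supports in $C\times K_C$, so its product with $x$ vanishes. Thus $\theta(x)\in W(K)$, and $\dim W(K)\geq5$ by (a). On the other hand, an ample class and $D_1$ are independent in $H^0(P^\circ,R^2f_*\Q)$, so $\dim W^\circ(K)\leq7-2$. Hence $H^2(K)$ is spanned by $W(K)$, $D_1$ and an ample class, which gives the last statement.
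\end{proof}

\begin{lemma}\label{vanishing}
Every class in $H^2(Y)$ vanishes on the smooth fibres of $f$.
\end{lemma}

\begin{proof}
Suppose that $x\in H^2(Y)$ does not. Over $P\setminus\Delta$, the local systems $R^2f_*\Q$ of $K$ and $Y$ coincide. By the global invariant cycle theorem \cite{Del} and Lemma \ref{kummer}, $x$ restricts to a non-zero multiple of an ample class on a smooth fibre. Thus $d:=f_*(x^m)\in H^0(P)=\Q$ is non-zero.

Let $\cC^*$ be the complement in $\cC$ of $\cD$ and of the singular points of the fibres of $p$. Consider the manifold $Y^*=\cC^*\times_PY$, with its projections $u:Y^*\to\cC^*$ and $v:Y^*\to Y$. The map $v$ is a surjective submersion, and its fibres over the dense open set $Y_{P\setminus\Delta}$ are compact and connected. Therefore $v_*\cO^*=\cO_Y^*$.

Over $V_i$, the universal sheaf $\cF$ is invertible on $Y^*$, so $\cF\otimes\tau_i\otimes\lambda_i$ is a trivialisation of $u^*\beta$. By Lemma \ref{translations}(ii), there are isomorphisms
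\[ g_{ij}^*\cF\otimes\tau_i\otimes\lambda_i\cong\cF\otimes N_{ij}\otimes\tau_i\otimes\lambda_i
=\cF\otimes\tau_j\otimes\lambda_j \]
on $Y^*$, locally on $Y$. In the Leray spectral sequence of $v$, the class $u^*\beta$ thus maps to zero in $H^0(Y,R^2v_*\cO^*)$ and in $H^1(Y,R^1v_*\cO^*)$. Hence $u^*\beta=v^*\gamma$ for some $\gamma\in H^2(Y,\cO^*)$. Gysin maps commute with base change by the submersion $p:\cC^*\to P$, so in $H^3(\cC^*)$ we have
\[ d\,\beta^\tp=u_*(u^*\beta^\tp\cup v^*x^m)=u_*v^*(\gamma^\tp\cup x^m)
=p^*f_*(\gamma^\tp\cup x^m)=0, \]
because $H^3(P)=0$.

However, $\cC\setminus\cD$ is an affine bundle over $A$, on which $\beta^\tp=-n\,a\cup E\neq0$ by \eqref{beta} and Lemma \ref{class}. All the curves are reduced away from $\cD$, so $\cC^*$ is obtained from $\cC\setminus\cD$ by removing a subvariety of codimension at least two. The restriction $H^3(\cC\setminus\cD)\to H^3(\cC^*)$ is then injective, which is a contradiction.
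\end{proof}

Putting these results together, we obtain our main theorem.

\begin{theorem}\label{main}
For $m=2$ and $m=3$, the manifold $Y$ of Definition \ref{Y} is a compact irreducible holomorphic symplectic manifold of dimension $2m$, with a Lagrangian fibration over $\mathbb{P}^m$, and
\[ b_2(Y)=5. \]
It is not homotopy equivalent to a compact K\"ahler manifold, to a Bogomolov--Guan manifold, or to a Shafarevich--Tate twist (in the sense of \cite{AR}) of a hyperk\"ahler manifold of type $K3^{[k]}$, generalised Kummer, $OG6$ or $OG10$.
\end{theorem}

\begin{proof}
The data required for the construction exist by Example \ref{example} and Lemma \ref{class}. The manifold $Y$ is irreducible holomorphic symplectic by Propositions \ref{forms} and \ref{pi1}. Since $H^0(P,R^1f_*\Q)$ and $H^3(P)$ vanish, the Leray spectral sequence gives an exact sequence
\[ 0\to H^2(P)\to W(Z)\to H^1(P,R^1f_*\Q)\to0 \]
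for $Z=K$ and $Z=Y$, with the same outer terms. Therefore $\dim W(Y)=5$. Similarly,
\[ \dim W^\circ(Z)\leq1+\dim H^1(P^\circ,R^1f_*\Q). \]
Equality holds for $Z=K$, because $f^*:H^*(P^\circ)\to H^*(K_{P^\circ})$ is injective, $K$ being projective. So $\dim W^\circ(Y)\leq5$. By Lemma \ref{vanishing}, every class in $H^2(Y)$ defines a section of $\cT_Y$, and this section is zero by Lemma \ref{monodromy}. Hence $H^2(Y)=W^\circ(Y)=W(Y)$ has dimension $5$.

The equality $H^2(Y)=W(Y)$ says that all of $H^2(Y)$ lies in the first step of the Leray filtration. The non-zero class $\xi$ lies in the second step. The filtration is multiplicative and its step $2m+1$ is zero, so
\[ \xi\cup x_1\cup\dots\cup x_{2m-1}=0\qquad\text{for all }x_i\in H^2(Y). \]
This is incompatible with the hard Lefschetz theorem. Finally, Bogomolov--Guan manifolds have $b_2=6$ \cite{KR}. The listed hyperk\"ahler manifolds have $b_2\geq7$, and a Shafarevich--Tate twist either preserves $b_2$ or lowers it by one \cite{Ab}.
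\end{proof}

\begin{remark}
The restriction $n\leq4$ was used to keep the non-reduced curves out of the overlaps $V_{ij}$. For $n\geq5$, the curves $C_0+2E_t$ are no longer isolated in $P$, and the construction does not apply. We do not determine the higher Betti numbers of $Y$, or how its deformation type depends on $a$.
\end{remark}

\section{Moduli spaces on Kodaira surfaces}

Let $B$, $T^*$ and $\varphi$ be as in Example \ref{example}, with $n=3$ and any $r\geq4$, and let $T$ be the curve dual to $T^*$. Let $\pi:X\to B$ be a principal $T$-bundle whose Chern class $c\in H_1(T,\Z)=H^1(T^*,\Z)$ is divisible by $3$ but not by $2$. Then $X$ is a primary Kodaira surface with relative Jacobian $J(X)=B\times T^*=A$.

There is a line bundle $\delta$ on $X$ whose spectral cover is the graph of $\varphi$. It is unique up to the free action of $\pi^*\Pic(B)$, and $c_1(\delta)^2=-2\deg\varphi$ \cite[\S2]{BM3}. We consider bundles $\cE$ of rank $r$ with
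\[ \det\cE\cong\delta,\qquad c_2(\cE)=c_2:=5-2r, \]
so that $\chi(\cE)=-2$. The simple ones form a possibly non-Hausdorff manifold $\cS$ of pure dimension $2rc_2-(r-1)c_1(\delta)^2=6$, which carries Mukai's symplectic form \cite{Mu,To}. For any Gauduchon metric, the moduli space $\cM_{\delta,c_2}$ of stable bundles is an open subset of $\cS$ \cite{LT}.

\subsection{The spectral construction}

We recall the following facts from \cite{BM1,BM2,BHT}; see also \cite{DP}. The spectral cover of $\cE$ is an effective divisor on $A$ of class $(r,\varphi,-\chi(\cE))$, whose points over $b$ add up to $\varphi(b)$. It contains $\{b\}\times T^*$ exactly when $\cE$ is not semistable on $\pi^{-1}(b)$.

The class of the torsor $X$ in $H^1(B,\cO(T))$ defines a class $\alpha\in H^2(A,\cO^*)$ with $\alpha^\tp=\pm[\mathrm{pt}]\otimes c\in H^2(B,\Z)\otimes H^1(T^*,\Z)$. The relative Fourier--Mukai transform $\Phi$ is an exact functor from $\alpha$-twisted sheaves on $A$, with support finite over $B$, to sheaves on $X$. It takes a sheaf of length one over $b$ to a line bundle on $\pi^{-1}(b)$. It restricts to an equivalence, compatible with families, between the sheaves that are also flat over $B$ and the bundles that are semistable on every fibre of $\pi$. Under this equivalence, the Fitting support is the spectral cover.

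In our case, the spectral covers lie in $\cH$. By Lemma \ref{curves}(i), they are reduced and have no components $\{b\}\times T^*$, so every bundle in $\cS$ is in the image of $\Phi$. The curves in $\cH$ whose points over each $b$ add up to $\varphi(b)$ form a $\mathbb{P}^2$-bundle
\[ \mathbb{P}_{\delta,c_2}\to\Pic^0(B), \]
whose fibres are complete linear systems. We take $P=|L|$ to be one of them. The cokernel of $L\cup:H^1(A,\Z)\to H^3(A,\Z)$ is annihilated by $3$, so $\alpha^\tp=-a\cup L$ for some $a$. Since $q_*(a\cup L)=\pm c$, this class satisfies \eqref{odd}. We are thus in the situation of section \ref{construction}.

\subsection{Compactification and reduction}

Let $\overline{\cM}$ be the quotient of $\cS$ obtained by identifying points that do not have disjoint neighbourhoods. Let $G$ be the kernel of the composition $\hat A\to A\to B$; it is a compact complex group of dimension one.

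\begin{theorem}\label{compactification}
(i) The space $\overline{\cM}$ is a compact connected holomorphic symplectic manifold of dimension $6$. The map $\cS\to\overline{\cM}$ is a local isomorphism, and the spectral cover defines a holomorphic map $\overline{\cM}\to\mathbb{P}_{\delta,c_2}$.

(ii) For every Gauduchon metric on $X$, the moduli space $\cM_{\delta,c_2}$ is non-compact and maps isomorphically onto a dense open subset of $\overline{\cM}$.

(iii) The group $G$ acts on the fibre $\overline{\cM}_P$ of $\overline{\cM}\to\Pic^0(B)$, and
\[ \overline{\cM}_P/G\cong Y/\Gamma, \]
where $Y$ is a fourfold as in Theorem \ref{main} and $\Gamma\cong(\Z/3)^2$.
\end{theorem}

\begin{proof}
Trivialise $\alpha$ on the universal curve over a small open subset of $\cH$, and let $V$ be the intersection of this subset with $\mathbb{P}_{\delta,c_2}$. Then $\Phi$ applies to ordinary sheaves $F$ on the curves $C\in V$. Two torsion-free sheaves of rank one on $C$ have isomorphic subsheaves of finite colength. Hence the line bundle
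\[ \det\Phi(F)\otimes\pi^*(\det\pr_{B*}F)^{-1} \]
depends only on $C$. It follows that $\det\Phi(F)\cong\delta$ if and only if $\det\pr_{B*}F\cong\eta(C)$, for a certain holomorphic map $\eta:V\to\Pic(B)$. In particular, $\chi(F)=\deg\eta$, and we can change the trivialisation so that this degree is $1$. Then
\[ \cS_V=\{F\in\Spl_V:\ \det\pr_{B*}F\cong\eta(C)\}. \]

The map $F\mapsto\det\pr_{B*}F$ on $\Spl$ factors through $\rho$, by density. By Proposition \ref{retraction}, $\rho$ therefore restricts to a surjective local isomorphism from $\cS_V$ onto its open subset $\cS_V\cap M$, which is Hausdorff and proper over $V$. Since $\hat A$ acts transitively on the values of $\det\pr_{B*}F$, all the fibres of $\cS_V\to V$ have dimension $3$. So the bundles with smooth spectral cover are dense in $\cS$. As $\rho$ is the identity on these, two points of $\cS_V$ are inseparable if and only if they have the same image under $\rho$. Thus
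\[ \overline{\cM}_V\cong\cS_V\cap M, \]
and $\overline{\cM}$ is a compact complex manifold. The symplectic form descends to it, again by density. It is connected because its fibres over smooth curves $C$ are torsors under $\ker(\Pic^0(C)\to B)$, which is connected by the Lefschetz theorem. This proves (i).

Normalise the degree on $X$ so that $\deg\pi^*H=\deg H$ for $H\in\Pic(B)$. A saturated subsheaf of $\Phi(F)$ has degree zero on the fibres of $\pi$, so it is semistable on the general one, and it determines a subcurve of $C$. If $C$ is integral, there is thus no subsheaf of intermediate rank, and $\Phi(F)$ is stable. If $C=C_0+E_1$, the only saturated subsheaves of intermediate rank are the line bundle $\Phi(F^1)$ and the kernel of the map onto the line bundle $\Phi(F_1)$. Since $E_1$ is a section of $A\to B$, any line bundle $H$ on $E_1$ satisfies $\deg\Phi(H)=\chi(H)+\deg\Phi(\cO_{E_1})$. Therefore, as in \cite[\S3.2]{BM3}, $\Phi(F)$ is stable if and only if
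\begin{equation}\label{stability}
\chi(F^1)<\mu<\chi(F_1),\qquad\text{where }\mu=\frac{\deg\delta}{r}-\deg\Phi(\cO_{E_1}).
\end{equation}
All such sheaves satisfy the inequalities of Proposition \ref{retraction} with $w=\lceil\mu\rceil$, so $\rho$ is injective on them. Hence $\cM_{\delta,c_2}\to\overline{\cM}$ is an open embedding with dense image.

Now cover $P$ by balls $V_i$, with trivialisations $\tau_i$ of $\alpha$ normalised as above. Each gives a continuous function $\mu_i$ on the part of $\tilde R$ over $V_i$, and $\mu_i-\mu_j=\pm\kappa_{ij}$, in the notation of Lemma \ref{monodromy}. If the $\mu_i$ took no integer values, the functions $\lceil\mu_i\rceil$ would be locally constant and $\kappa$ would vanish, which is not the case. So $\mu$ is an integer for some curve $C$. For $w=\mu$, the line bundles on $C$ with $\chi(F_1)=\mu$ satisfy the inequalities of Proposition \ref{retraction} but not \eqref{stability}. The corresponding points of $\overline{\cM}$ are not in the image of $\cM_{\delta,c_2}$, which is therefore non-compact. This proves (ii).

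The line bundles $\tau_j\otimes\tau_i^{-1}$ have degree zero, by our normalisation. The space $\overline{\cM}_P$ is glued from subspaces of the $M_{V_i}$ by the associated maps $g_{\tau_j\otimes\tau_i^{-1}}$. Each of these subspaces meets every $\hat A$-orbit, and an element of $\hat A$ takes one of its points back into it exactly when that element lies in $G$. Hence $\overline{\cM}_P/G$ is glued from the spaces $M_{V_i}/\hat A=K_{V_i}/\Gamma$. Construct $Y$ starting from these same $\tau_i$. By Lemma \ref{norm}, the $N_{ij}$ then differ from the $\tau_j\otimes\tau_i^{-1}$ only by families of elements of $\hat A$. They induce the same gluing of the spaces $K_{V_i}/\Gamma$, which proves (iii).
\end{proof}

\end{document}
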